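\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\Pm}{P_{\max}}
\newcommand{\as}{\mathrm{as}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}

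\begin{document}
\title{Coulomb scattering in the infrared-singular Nelson model.\\
Perturbation theory to all orders and the Rutherford formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the scattering matrix of $N$ electrons in the infrared-singular massless Nelson model has an asymptotic expansion to all orders in the coupling constant. Its coefficients are those of the Dyson series with Faddeev--Kulish modifiers, whose infrared divergences are shown to cancel in every order. For the wave operators the expansion holds in norm on a dense domain. For two electrons the leading term of the inclusive scattering probability is given by the Rutherford formula. In particular, scattering is non-trivial. The proof interpolates between a non-perturbative approximation of the dynamics and an expansion in connected kernels, whose terms grow only logarithmically with time. The coupling is weak and the ultraviolet cut-off is fixed.
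\end{abstract}

\section{Introduction and results}

Collisions of charged particles are computed from a perturbation series whose terms are infrared divergent \cite{BN37,YFS61}. The remedy proposed by Faddeev and Kulish \cite{FK70}, after Dollard \cite{Do64}, is to compare the true dynamics with one in which the charges follow prescribed trajectories and act as classical sources of photons. Two facts are needed to turn this into a theory of Coulomb scattering. The divergences must cancel in every order, and the resulting series must describe the dynamics of the Hamiltonian at non-zero coupling. In this paper we prove both facts for the massless Nelson model, and we use them to derive the Rutherford formula.

Earlier work has treated the two sides of this problem separately. On the non-perturbative side, scattering states of one electron with its soft photon cloud were constructed by Pizzo \cite{Pi03,Pi05}, following Fr\"ohlich \cite{Fr73}; see also \cite{CFP10,BDG21}. Dybalski and Pizzo set out to put the collision of two electrons on the same footing. They constructed two-electron states for infrared-regular form factors \cite{DP1}, and atom-electron states in which one particle is infrared singular \cite{DP4}. These papers do not compute a scattering amplitude. The question of a non-perturbative meaning of the Faddeev--Kulish scattering matrix is posed in \cite{Dy17}. On the perturbative side, Duch \cite{Du19} defined this matrix in relativistic models as an adiabatic limit, proved that the limit exists up to second order, and stated the expectation that it exists in all orders; see the review \cite{DD23}. Dollard modifiers were combined with adiabatic switching in a simplified model in \cite{MS16}, and implemented in the Born series of potential scattering in \cite{PU26}. Expansions of exact scattering amplitudes to all orders are known in massive $P(\phi)_2$ models \cite{EEF76,OS76} and, with coefficients depending on the coupling, for photons scattered by a bound atom \cite{BFP07}. We know of no such result for colliding infraparticles.

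Let us outline the argument. We switch the coupling $\la$ on and off over a time $T$ and denote by $\cW^\pm_T(\la)$ the wave operators relative to the Faddeev--Kulish dynamics. Their Taylor coefficients in $\la$ are the terms of ordinary perturbation theory. We prove two estimates on a dense set of vectors $\Psi$. The first holds at fixed small $\la$:
\begin{equation}\label{i1}
\|\cW^\pm_T(\la)\Psi-\cW^\pm(\la)\Psi\|\le CT^{-1/8}.
\end{equation}
By itself it says nothing about Taylor coefficients, since a derivative in $\la$ may cost a factor $T$. The second estimate says that for every $a>0$, however small,
\begin{equation}\label{i2}
\cW^\pm_T(\la)\Psi=(\text{a polynomial in $\la$ of bounded degree})+O(T^{-L}),\qquad |\la|\le T^{-a},
\end{equation}
with $L$ as large as we please. On such an interval the coefficient of order $m$ of a polynomial is bounded by $CT^{am}$ times its supremum. Hence (\ref{i1}) forces all the coefficients to converge. Choosing $T$ as a large power of $1/|\la|$ then shows that their limits form the asymptotic expansion of $\cW^\pm(\la)\Psi$.

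The main difficulty is (\ref{i2}). The self-energy of each electron produces powers of $T$ in every order, and they have to cancel in the presence of soft photons and of the other electrons. We assign each photon to an electron and write the dressing of that electron as an exponential $e^Y$ of creation operators, as in the coupled cluster method \cite{CK60}. Conjugation by $e^Y$ removes all self-energy terms at once. Each remaining vertex gains a factor $1/|t|$, so that only powers of $\log T$ survive. The infrared regularity of connected terms, on which this rests, also underlies the analysis of the ground state energy in \cite{AH12}.

The rest of this section defines the model and states the results. Section~\ref{main} deduces the main theorem from the two estimates, which are proved in Sections~\ref{fixed} and \ref{formal}. The Rutherford formula is derived in Section~\ref{ruth}. Section~\ref{nsp} supplies the bounds on oscillatory integrals, and Appendix~\ref{app} the spectral input.

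\subsection{The model}

Let $\F$ be the symmetric Fock space over $L^2(\R^3_k)$, with vacuum $\Omega$, number operator $\cN$, and energy and momentum operators $\Hf=d\Gamma(|k|)$, $\Pf=d\Gamma(k)$. We write
\[
\Phi(f)=a^*(f)+a(f),\qquad W(f)=e^{a^*(f)-a(f)},\qquad f_y(k)=e^{-ik\cdot y}f(k),
\]
where $a(f)$ is antilinear in $f$. The Hamiltonian of $N$ electrons acts on $\cH=L^2(\R^{3N}_x;\F)$:
\begin{equation}
H(\la)=H_0+\la V,\qquad H_0=-\frac12\sum_{j=1}^N\Delta_{x_j}+\Hf,\qquad V=\sum_{j=1}^N\Phi(v_{x_j}),\qquad v(k)=\frac{\chi(k)}{\sqrt{2|k|}}.
\end{equation}
Here $\chi$ is smooth and radial, $0\le\chi\le1$, $\chi=1$ near zero, and $\chi=0$ for $|k|\ge1$. This is the infrared-singular case $\overline\alpha=0$ of \cite{DP1}. The operator $H(\la)$ is self-adjoint on the domain of $H_0$. Everything below commutes with permutations of the electrons, so the results also hold for Bose and Fermi statistics.

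\subsection{Spectral theory}

One electron of total momentum $P$ is described by the operator
\[
H(P,\la)=\tfrac12(P-\Pf)^2+\Hf+\la\Phi(v)\quad\text{on }\F,\qquad E(P,\la):=\inf\operatorname{spec}H(P,\la).
\]
We use the following consequence of the main theorem of Abdesselam and Hasler.

\begin{theorem}[\cite{AH12}]\label{AH}
The function $E$ is real analytic in a neighbourhood of $\{|P|<1\}\times\{0\}$.
\end{theorem}

Fix any $0<\Pm<1$ and set $\cB=\{|P|<\Pm\}$. Since $E(P,0)=P^2/2$, we have for small $\la$
\begin{equation}\label{conv}
|\nabla E|\le \bar u:=\tfrac12(1+\Pm)<1,\qquad \nabla^2E\ge\tfrac12\qquad\text{on }\overline\cB,
\end{equation}
where $\nabla$ is the gradient in $P$.

An infrared cut-off enters only the proofs. Let $\chi_1$ be smooth and radial, $0\le\chi_1\le1$, with $\chi_1=0$ for $|k|\le1$ and $\chi_1=1$ for $|k|\ge2$. Put $\chi_\si(k)=\chi_1(k/\si)$ and $v^\si=\chi_\si v$. Replacing $v$ by $v^\si$ defines $H_\si(\la)$, $H_\si(P,\la)$ and $E_\si(P,\la)$. We set $K_\si=H_\si(P,\la)-E_\si(P,\la)$.

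\begin{proposition}\label{spec}
Let $\eta,\mu>0$. There is $\la_*>0$ such that for $|P|\le\Pm$, $|\la|\le\la_*$ and small $\si>0$ there are vectors $\psi_\si,X_\si\in\F$ with the following properties. They are smooth in $\zeta=(P,\la)$ and contain only photons with $\si\le|k|\le1$. Moreover:
\begin{enumerate}
\item[(a)] $K_\si\psi_\si=0$, $\|\psi_\si\|=1$, $\psi_\si(P,0)=\Omega$ and $K_\si X_\si=\pa_\la\psi_\si$.
\item[(b)] For $Z\in\{\psi_\si,\si X_\si\}$, all multi-indices $\gamma$ and all $L$,
\[
\|e^{\mu\cN}\pa_\zeta^\gamma Z\|\le C_\gamma\si^{-\eta(1+|\gamma|)},\qquad
\|e^{\mu\cN}a(v^\si_y)Z\|\le C_L\si^{-C}(\si|y|)^{-L}.
\]
\item[(c)] $|\pa_\zeta^\gamma E_\si|\le C_\gamma\si^{-\eta|\gamma|}$, $|E-E_\si|\le C\si$, and
\[
E_\si-E=\la^2\int\frac{v^2-(v^\si)^2}{|k|-k\cdot\nabla E}\,dk+O(\si^{3/2-\eta}).
\]
\end{enumerate}
\end{proposition}

Bounds of this kind for two derivatives in $P$ are proved in \cite{DP2}. We need higher derivatives and derivatives in $\la$, so we give a proof in Appendix~\ref{app}. It is a version of the iterative method of \cite{Pi03} with complex parameters.

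\subsection{Scattering theory}

A \emph{switching function} is a function $g\in C_0^\infty(\R)$ with $0\le g\le1$ and $g=1$ on $[-1,1]$. Put $\la_t=\la g(t/T)$ and let $U(t,s)$ be the unitary propagator of $H(\la_t)$. For momenta $p=(p_1,\dots,p_N)\in\cB^N$ define
\[
y_j(t)=\int_0^t\nabla E(p_j,\la_s)\,ds,\qquad
\nu_j(t,k)=|k|-k\cdot\dot y_j(t),\qquad J(t)=\la_t\sum_jv_{y_j(t)}.
\]
By Fourier transformation in $x$ we regard $\cH^\as=L^2(\cB^N;\F)$ as a subspace of $\cH$. The Faddeev--Kulish Hamiltonian on $\cH^\as$ is obtained by substituting $y_j(t)$ for $x_j$, cf.\ \cite{FK70,Dy17}:
\[
H^\as(t)=\sum_j\Big(E(p_j,\la_t)+\la_t^2\int\frac{v^2}{\nu_j}\,dk\Big)+\Hf+\Phi(J(t)).
\]
The integral compensates the self-energy of the classical source. The propagator of $H^\as$ from time zero is explicit:
\begin{gather}
U^\as(t)=e^{-i\cE(t,p)+i\theta(t,p)}\,W(\alpha(t))\,e^{-it\Hf},\qquad
\alpha(t)=-i\int_0^te^{-i|k|(t-s)}J(s)\,ds,\label{Uas}\\
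\cE(t,p)=\sum_j\int_0^tE(p_j,\la_s)\,ds,\qquad
\theta(t,p)=-\int_0^t\Big(\la_s^2\sum_j\int\frac{v^2}{\nu_j}\,dk+\re\langle J,\alpha\rangle\Big)ds.\label{theta}
\end{gather}
The Weyl operator carries the photon cloud, and $\theta$ contains the Coulomb phase. Both propagators are free outside the support of $g(\cdot/T)$. Therefore
\begin{equation}
\cW_T^\pm(\la):=U(0,t)\,U^\as(t)\quad(\pm t\text{ large}),\qquad S_T(\la):=\cW_T^+(\la)^*\,\cW_T^-(\la)
\end{equation}
do not depend on $t$. The maps $\cW^\pm_T:\cH^\as\to\cH$ are isometries, and $S_T$ is Dyson's scattering matrix multiplied on both sides by Faddeev--Kulish modifiers.

Let $\mathcal O=\{p\in\cB^N: p_i\ne p_j\text{ for }i\ne j\}$. Let $\cD\subset\cH^\as$ be the dense subspace spanned by the vectors
\begin{equation}\label{Psi}
\Psi=h\otimes\Xi,\qquad h\in C_0^\infty(\mathcal O),\qquad \Xi=a^*(f_1)\cdots a^*(f_n)\Omega,\qquad f_l\in C_0^\infty(\R^3\setminus\{0\}),\quad n\geq 0.
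\end{equation}
For $\Psi\in\cD$ let $\cW^\pm_{T,m}\Psi$ be the Taylor coefficient of order $m$ of $\cW^\pm_T(\la)\Psi$ at $\la=0$. It is a finite sum of terms of the Dyson series, applied to Taylor coefficients of (\ref{Uas}). The corresponding coefficient of $S_T$ is the form $S_{T,m}=\sum_{l=0}^m(\cW^+_{T,l})^*\cW^-_{T,m-l}$ on $\cD$. Our main result is the following.

\begin{theorem}\label{thm1}
For every $N\ge1$ and $\Pm<1$ there is $\la_0>0$ such that, for $|\la|\le\la_0$, the following holds. None of the limits depends on the switching function.
\begin{enumerate}
\item[(a)] The strong limits $\cW^\pm(\la)=\lim_{T\to\infty}\cW_T^\pm(\la)$ exist and are isometries. For $G\in C_0^\infty(\R^{3N})$ and $u(p)=(\nabla E(p_j,\la))_{j=1}^N$,
\begin{equation}\label{vel}
\lim_{t\to\pm\infty}e^{itH(\la)}G(x/t)e^{-itH(\la)}\,\cW^\pm(\la)=\cW^\pm(\la)\,G(u(p))\quad\text{strongly}.
\end{equation}
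\item[(b)] Perturbation theory is infrared finite in every order: for $\Psi\in\cD$ and all $m$, the limits $\cW_m^\pm\Psi=\lim_{T\to\infty}\cW^\pm_{T,m}\Psi$ exist in norm.
\item[(c)] Perturbation theory is asymptotic to the exact theory: for $\Psi,\Psi'\in\cD$ and all $m$,
\begin{gather}
\Big\|\cW^\pm(\la)\Psi-\sum_{l=0}^m\la^l\,\cW^\pm_l\Psi\Big\|\le C_{m,\Psi}|\la|^{m+1},\label{expW}\\
\langle\Psi',S(\la)\Psi\rangle=\sum_{l=0}^m\la^l\lim_{T\to\infty}\langle\Psi',S_{T,l}\Psi\rangle+O(|\la|^{m+1}),\label{expS}
\end{gather}
where $S(\la)=\cW^+(\la)^*\cW^-(\la)$ is the exact scattering matrix.
\end{enumerate}
\end{theorem}

Part (a) provides the objects to be expanded; the substance of the theorem is in (b) and (c). The theorem is deduced in Section~\ref{main} from Propositions~\ref{propA} and \ref{propB}. We do not claim that the series converges, and we do not address asymptotic completeness.

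The expansion determines the leading order of the collision probability, summed over all final photon states. For $N=2$, $h\in C_0^\infty(\mathcal O)$ and $p'\notin\supp h$, set
\begin{equation}\label{T}
(\mathcal Th)(p')=2\pi i\int dq\;\delta\big(\tfrac12|p'|^2-\tfrac12|p|^2\big)\,\frac{\chi(q)^2}{|q|^2-q_0^2}\,h(p),
\end{equation}
where $p=(p_1'-q,p_2'+q)$, $|p|$ is the norm in $\R^6$, and $q_0=\frac12(p_1'^2-p_1^2)$ is the energy transfer.

\begin{theorem}\label{thm2}
Let $N=2$ and $\Psi=h\otimes\Omega$, where $h\in C_0^\infty(\mathcal O)$ is supported in $|p|<\min(\Pm,1/2)$. For every Borel set $\Lambda\subset\cB^2$ disjoint from $\supp h$ we have, as $\la\to0$,
\begin{equation}
\|\mathbf 1_\Lambda(p)\,S(\la)\Psi\|^2=\la^4\int_\Lambda|(\mathcal Th)(p')|^2\,dp'+o(\la^4).
\end{equation}
Moreover, $\|\cW^-\Psi-\cW^+S\Psi\|^2=o(\la^4)$, so no other channel contributes at this order.
\end{theorem}

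At total momentum zero we have $q_0=0$. Then $\la^2\mathcal T$ is the Born term of the Coulomb potential $-2\pi^2\la^2/|x_1-x_2|$, multiplied by $\chi(q)^2$. Where $\chi(q)=1$, the associated cross-section at scattering angle $\vartheta$ is Rutherford's:
\[
\frac{d\sigma}{d\Omega}=\frac{(2\pi^2\la^2)^2}{16\,|p_1|^4\sin^4(\vartheta/2)}.
\]
For $h\ge0$, $h\neq0$ with small support, $\mathcal Th$ does not vanish identically. Hence for all sufficiently small $\la\ne0$ the electrons change their velocities with positive probability.

\medskip\noindent\textbf{Standing assumptions and conventions.}
\begin{enumerate}
\item Until Section~\ref{ruth} we treat incoming states. Outgoing states follow by time reversal, that is, complex conjugation combined with $k\to-k$ and $g\to g(-\cdot)$.
\item We fix $\Psi$ as in (\ref{Psi}), a compact neighbourhood $\mathcal K\subset\mathcal O$ of $\supp h$, and $s_0$ with $\supp g\subset(-s_0,s_0)$. We take $T$ large, $-s_0T\le t\le0$ and $p\in\mathcal K$. By (\ref{conv}),
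\begin{equation}\label{sep}
|y_j(t)|\le\bar u|t|,\qquad |y_i(t)-y_j(t)|\ge\tfrac12|t||p_i-p_j|\ge c|t|\quad(i\ne j).
\end{equation}
\item Constants $C,c>0$ may depend on $\Psi$, $\mathcal K$, $s_0$, on finitely many derivatives of $g$, and on the order of an expansion. They do not depend on $T,t,\si,\la$ or on momenta. A quantity is \emph{negligible} if it is $O(T^{-L})$ for every $L$.
\item $D$ denotes any finite product of the derivations $\pa_p$, $\pa_\la$, $t\pa_t$ and $|k_l|\pa_{k_l}$, where $k_l$ is a photon momentum.
\end{enumerate}

\section{Main ingredients of the proof}\label{main}

\subsection{Two approximations and their comparison}

\begin{proposition}\label{propA}
There is $\la_0>0$, depending only on $N$, $\Pm$ and $\chi$, such that for $|\la|\le\la_0$ there are vectors $\Psi^\dr_T$, independent of $g$, with
\begin{equation}\label{A1}
\|\cW_T^-(\la)\Psi-e^{-iTH(\la)}\Psi_T^\dr\|\le CT^{-1/8}.
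\end{equation}
For $G\in C_0^\infty(\R^{3N})$ they satisfy $\|G(-x/T)\Psi_T^\dr-(G(u(p))\Psi)^\dr_T\|\to0$ as $T\to\infty$.
\end{proposition}

\begin{proposition}\label{propB}
Let $0<a\le1$ and $L\ge1$. There are $\cH$-valued polynomials $Q_T(\la)$, of degree bounded independently of $T$, such that
\[
\|\cW_T^-(\la)\Psi-Q_T(\la)\|\le CT^{-L}\qquad\text{for }|\la|\le T^{-a}.
\]
\end{proposition}

We also need two elementary bounds. The interaction $V$ is bounded on vectors with at most $n$ photons. By unitarity of $U$, the Dyson series of $U(t,s)Z$ for such a vector $Z$, truncated at order $m$, has a remainder bounded by
\begin{equation}\label{dyson}
C_{m,n}(|\la||t-s|)^{m+1}\|Z\|.
\end{equation}
The $\la$-derivatives of $\cE,\theta,\alpha$ grow at most polynomially in $T$, and $\alpha=0$ at $\la=0$. So the Taylor coefficients of $U^\as(-s_0T)\Psi$ have bounded photon number, and (\ref{dyson}) gives, for some exponents $\kappa_m\geq 0$,
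\begin{equation}\label{crude}
\Big\|\cW_T^-(\la)\Psi-\sum_{l\le m}\la^l\cW^-_{T,l}\Psi\Big\|\le C_mT^{\kappa_m}|\la|^{m+1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm1}]
(a) Let $T\le T'\le2T$. The operator $\cW_{T'}^-$ equals the operator $\cW_T^-$ built from the switching function $g(\cdot\,T/T')$. Applying (\ref{A1}) to both switching functions gives $\|\cW_T^-\Psi-\cW_{T'}^-\Psi\|\le CT^{-1/8}$. Summing over dyadic intervals, we obtain the limit and the bound (\ref{i1}). The limit does not depend on $g$, by (\ref{A1}). Convergence extends to $\cH^\as$ because the $\cW_T^-$ are isometries. Since $e^{iTH(\la)}\cW^-\Psi-\Psi_T^\dr\to0$, the last part of Proposition~\ref{propA} gives (\ref{vel}).

(b) By equivalence of norms on scalar polynomials and duality, a vector-valued polynomial $Q=\sum_l\la^lQ_l$ of bounded degree obeys
\begin{equation}\label{markov}
\|Q_l\|\le Cr^{-l}\sup_{|\la|\le r}\|Q(\la)\|.
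\end{equation}
Fix $m$ and set
\[
n=2m+1,\qquad a=\frac1{32(m+1)},\qquad b=\kappa_n+a(n+1)+1,\qquad L=bn+1.
\]
Let $Q_T$ be given by Proposition~\ref{propB}. It is bounded for $|\la|\le T^{-a}$, so $\|Q_{T,l}\|\le CT^{al}$. Hence
\begin{equation}\label{tail}
\Big\|\sum_{l>n}\la^lQ_{T,l}\Big\|\le C(|\la|T^a)^{n+1}\qquad\text{for }|\la|\le T^{-a}.
\end{equation}
Together with (\ref{crude}), this bounds $\sum_{l\le n}\la^l(Q_{T,l}-\cW^-_{T,l}\Psi)$ by $CT^{-bn-1}$ for $|\la|\le T^{-b}$. By (\ref{markov}),
\[
\|Q_{T,l}-\cW^-_{T,l}\Psi\|\le CT^{-1},\qquad l\le n.
\]
Next let $T\le T'\le 2T$. By (\ref{i1}), $\|Q_T-Q_{T'}\|\le CT^{-1/8}$ for $|\la|\le(2T)^{-a}$. Since $an\le1/16$, (\ref{markov}) gives $\|Q_{T,l}-Q_{T',l}\|\le CT^{-1/16}$ for $l\le n$. Thus $Q_{T,l}$ and $\cW^-_{T,l}\Psi$ converge to a common limit $\cW_l^-\Psi$, at the rate $T^{-1/16}$.

(c) Given a small $\la\neq0$, define $T$ by $|\la|=T^{-2a}$. Then $T^{-1/16}=|\la|^{m+1}$, and the right-hand side of (\ref{tail}) equals $C|\la|^{m+1}$. Therefore
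\[
\cW^-(\la)\Psi=Q_T(\la)+O(|\la|^{m+1})=\sum_{l\le n}\la^l\cW_l^-\Psi+O(|\la|^{m+1}).
\]
This is (\ref{expW}). Asymptotic expansions are unique, so the coefficients do not depend on $g$. Taking scalar products gives (\ref{expS}).
\end{proof}

\subsection{Assigning photons to electrons}

The proofs of both propositions use $N+1$ copies of Fock space, $\mathfrak F=\F^{\otimes(N+1)}$. Copy $0$ holds free incoming photons, and copy $j\ge1$ holds the photons attached to electron $j$. An index $j$ on an operator indicates the copy on which it acts, and $\cN$ denotes the total photon number. Let $I:\mathfrak F\to\F$ be the second quantization of $(f_0,\dots,f_N)\mapsto\sum_jf_j$, the identification operator of \cite{DG99}. It preserves the photon number and satisfies
\begin{equation}\label{I}
a^*(f)I=Ia_j^*(f),\qquad a(f)I=I\sum_{i=0}^Na_i(f),\qquad \|IF\|\le\|(N+1)^{\cN/2}F\|.
\end{equation}
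Set $I_{t,x}=I\exp\big(-it\Hf^{(0)}-i\sum_{j\ge1}x_j\cdot\Pf^{(j)}\big)$. Applied to product vectors, this is the multiplication of dressed electrons performed by the renormalized creation operators in \cite{DP1}. From (\ref{I}) we get the exact identity
\begin{equation}\label{id}
(H_\si(\la)-i\pa_t)\,e^{ip\cdot x}I_{t,x}F
=e^{ip\cdot x}I_{t,x}\Big(\sum_{j\ge1}H^{(j)}_\si(p_j,\la)+\la\sum_{j\ge1}\sum_{i\ne j}a_i(w_{ij})-i\pa_t\Big)F
\end{equation}
for $F=F(t)$ independent of $x$. Here
\[
w_{ij}=e^{-ik\cdot(x_j-x_i)}v^\si\quad(i\ge1),\qquad w_{0j}=e^{i|k|t-ik\cdot x_j}v^\si.
\]
Thus different copies are coupled by annihilation operators only. For an $\F$-valued amplitude $A$ we write
\[
[A](t,x)=(2\pi)^{-3N/2}\int e^{ip\cdot x-i\cE(t,p)}A(t,x,p)\,dp.
\]

Finally, we split the classical field $\alpha$ into a retarded part and a free part:
\begin{equation}\label{rho}
\alpha=\rho+\alpha^\fr,\qquad \rho(t)=\sum_je^{-ik\cdot y_j(t)}\rho_j(t),\qquad\alpha^\fr(t)=-e^{-i|k|t}\rho(0),
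\end{equation}
where
\begin{equation}\label{rhoj}
\rho_j(t,k)=-iv(k)\int_{-\infty}^t\la_s\exp\Big(-i\int_s^t\nu_j(s',k)\,ds'\Big)ds.
\end{equation}
Both $\alpha$ and $\rho$ solve $i\dot f=|k|f+J$, and $\rho$ vanishes for $t\le-s_0T$.

\section{Dressed approximants at fixed coupling}\label{fixed}

In this section we prove Proposition~\ref{propA}. We take
\[
\si=T^{-5/6},\qquad -s_0T\le t\le-T.
\]
Photons above $\si$ will follow their electron adiabatically, and photons below $\si$ will be treated as a classical field. We apply Proposition~\ref{spec} with $e^\mu=N+2$ and with a small $\eta$, fixed below in terms of $N$. By (\ref{I}), the weight $e^{\mu\cN}$ then controls $\cN^lI_{t,x}$ for every $l$.

The first order adiabatic approximation of one electron is
\[
\phi(t,P)=\psi_\si(P,\la_t)+i\dot\la_tX_\si(P,\la_t).
\]
By Proposition~\ref{spec}(a),(b), with $K_\si$ taken at the coupling $\la_t$,
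\begin{equation}\label{adi}
(K_\si-i\pa_t)\phi=\pa_t(\dot\la_tX_\si),\qquad\|e^{\mu\cN}\pa_t(\dot\la_tX_\si)\|\le CT^{-2}\si^{-1-2\eta}.
\end{equation}
Define
\begin{equation}\label{ans}
F=\Xi\otimes\phi(t,p_1)\otimes\dots\otimes\phi(t,p_N),\qquad\beta=\alpha-\chi_\si\rho,\qquad
\Psi^\dr(t)=[\,he^{i\theta}W(\beta)I_{t,x}F\,].
\end{equation}
At $t=-s_0T$ we have $\phi=\Omega$ and $\beta=\alpha$, so $\Psi^\dr(t)=U^\as(t)\Psi$.

We check that the amplitude in (\ref{ans}) is admissible in the sense of Lemma~\ref{packet}, which means that each $p$-derivative costs at most $T^{1/2}$. We have $\beta=\alpha^\fr+(1-\chi_\si)\rho$. On the support of $1-\chi_\si$ a $p$-derivative of $e^{-ik\cdot y_j}$ costs $C\si T$. So Lemma~\ref{field} gives
\[
\|\pa_p^\gamma\beta\|\le C(\si T)^{|\gamma|}(\log T)^{1/2},\qquad|\pa_p^\gamma\theta|\le C(\log T)^2.
\]
Derivatives of Weyl operators are given by
\begin{equation}\label{dW}
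\pa W(\beta)=W(\beta)\big(a^*(\pa\beta)-a(\pa\beta)+i\operatorname{Im}\langle\beta,\pa\beta\rangle\big).
\end{equation}
Hence a $p$-derivative costs at most $\si T\log T+\si^{-\eta}\ll T^{1/2}$. The same bounds hold after applying $H_0$ or $\pa_t$. By Lemma~\ref{packet} and its proof, $\Psi^\dr$ is therefore a $C^1$ function of $t$ with values in $\cH$, and continuous with values in the domain of $H_0$.

\begin{lemma}\label{resid}
If $\eta$ is small enough, depending only on $N$, then $\|(H(\la_t)-i\pa_t)\Psi^\dr(t)\|\le CT^{-9/8}$.
\end{lemma}

\begin{proof}
Put $J_x=\la_t\sum_jv_{x_j}$. We have $i\dot\beta=|k|\beta+(1-\chi_\si)J$ and
\[
H(\la_t)W(\beta)=W(\beta)\big(H(\la_t)+\Phi(|k|\beta)+\langle\beta,|k|\beta\rangle+2\re\langle J_x,\beta\rangle\big).
\]
Together with (\ref{dW}) and (\ref{id}) this gives
\[
(H(\la_t)-i\pa_t)\Psi^\dr=[\,he^{i\theta}W(\beta)(R_1+R_2+R_3+R_4)\,],
\]
where
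\begin{align*}
R_1&=I_{t,x}\Big(\sum_jK_\si^{(j)}-i\pa_t\Big)F,&
R_2&=\la_tI_{t,x}\sum_{j\ge1}\sum_{i\ne j}a_i(w_{ij})F,\\
R_3&=\Phi\big((1-\chi_\si)(J_x-J)\big)I_{t,x}F,&
R_4&=d\,I_{t,x}F,
\end{align*}
and $d$ is the scalar
\[
d=\sum_j(E_\si-E)(p_j,\la_t)+\dot\theta+2\re\langle J_x,\beta\rangle-\re\langle(1-\chi_\si)J,\beta\rangle.
\]
The four amplitudes are admissible, by the bounds above, Proposition~\ref{spec}(c) and Lemma~\ref{field}. By Lemma~\ref{packet} it suffices to bound them for $|x-y(t)|\le2T^{1/2+\eps}$, with $\eps>0$ small. In this region (\ref{sep}) gives $|x_i-x_j|\ge cT$ and $|x_j|\le\frac12(1+\bar u)|t|$. Put $\Gamma=\si^{-(N+1)\eta}$.

By (\ref{adi}), $\|R_1\|\le C\Gamma T^{-2}\si^{-1}$. The terms of $R_2$ with $i\ge1$ are negligible by Proposition~\ref{spec}(b), because $\si T=T^{1/6}$. Those with $i=0$ contain a factor $\langle w_{0j},f_l\rangle$, which is negligible by Lemma~\ref{osc}. Since $\|(1-\chi_\si)(J_x-J)\|\le C\si^2|x-y|$, we have $\|R_3\|\le C\Gamma\si^2T^{1/2+\eps}$.

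Inserting (\ref{theta}) and (\ref{rho}) into $d$, we find
\[
d=\sum_j\Big(E_\si-E-\la_t^2\int\frac{v^2}{\nu_j}\,dk\Big)-\re\langle J,\chi_\si^2\rho\rangle
+\re\langle J,\chi_\si\alpha^\fr\rangle+2\re\langle J_x-J,\beta\rangle.
\]
The scalar products of $\chi_\si\alpha^\fr$ with $J$ and $J_x$ are negligible by Lemmas~\ref{osc} and \ref{field}. We have $\beta=\chi_\si\alpha^\fr+(1-\chi_\si)\alpha$ and $|\alpha|\le C|k|^{-3/2}$. So the last two terms of $d$ are $O(\si^2T^{1/2+\eps})$.

In $\langle J,\chi_\si^2\rho\rangle$ the terms involving two different electrons are negligible, by (\ref{sep}) and Lemma~\ref{osc}. In the others we use Lemma~\ref{field} with $n=2$. The correction $\rho_j^{(1)}$ is imaginary and drops out, so
\[
-\re\langle J,\chi_\si^2\rho\rangle=\la_t^2\sum_j\int\frac{(v^\si)^2}{\nu_j}\,dk+O(\si^{-1}T^{-2}).
\]
By Proposition~\ref{spec}(c), this sum cancels the first sum in $d$ up to $O(\si^{3/2-\eta})$.

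Altogether the residual has norm at most
\[
CT^{3N\eps}\,\Gamma\,\big(T^{-2}\si^{-1}+\si^2T^{1/2+\eps}+\si^{3/2-\eta}\big).
\]
For $\eps=\eta=0$ the three terms are $T^{-7/6}$, $T^{-7/6}$ and $T^{-5/4}$. The lemma follows for $\eps$ and $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
We have $U(0,-T)=e^{-iTH(\la)}$. So Lemma~\ref{resid} and Duhamel's formula give (\ref{A1}) with $\Psi^\dr(-T)$ in place of $\Psi^\dr_T$.

At $t=-T$ the quantities $\cE,\theta,\alpha,y_j,\phi$ do not depend on $g$. By Lemma~\ref{field}, $\chi_\si(\rho_j+\la v/\nu_j)$ is negligible at this time, together with its $p$-derivatives. Define $\Psi_T^\dr$ by (\ref{ans}) at $t=-T$, with $\rho_j$ replaced by $-\la v/\nu_j$ in the term $\chi_\si\rho$. This vector does not depend on $g$. By (\ref{dW}) and Lemma~\ref{packet}, it differs negligibly from $\Psi^\dr(-T)$.

The last assertion follows from Lemma~\ref{packet}. Indeed $y(-T)=-Tu(p)$, so the additional factor $G(-x/T)-G(u(p))$ is $O(T^{-1/2+\eps})$ in the relevant region.
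\end{proof}

\section{Cancellation of infrared divergences}\label{formal}

In this section we prove Proposition~\ref{propB}. Given $a$ and $L$, we set
\begin{equation}\label{par}
\si=T^{-L-2},\qquad t_0=T^{a/2},\qquad\eta=\frac a{2(L+2)},
\end{equation}
and fix an integer $M$ with $a(M+1)/2\ge L+2$. We work with $-s_0T\le t\le-1$. The symbol $\lesssim$ denotes an inequality up to a constant and a power of $\log T$.

Consider finite sums of monomials
\[
\int F(t,p,\la;k_1,\dots,k_n)\,a^*_{i_1}(k_1)\cdots a^*_{i_n}(k_n)\,dk,\qquad n\ge0,
\]
where the number of terms and their degrees do not depend on $T$. We identify such a sum with the vector it creates from the vacuum of $\mathfrak F$. Let $|k|_1$ be the sum of the $|k_l|$ over the photons in the copies $1,\dots,N$. For a weight $m=m(t,k)$, we say that the sum belongs to $\cS(m)$ if its kernels are smooth, are supported in $\si\le|k_l|\le C$, and satisfy
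\[
|DF|\lesssim m\prod_{l=1}^n|k_l|^{-3/2}\qquad\text{for every }D.
\]
Elements of $\cS(1)$ have Fock norm $\lesssim1$. Multiplication by an element of $\cS(1)$ preserves both $\cS(1)$ and $\cS(|t|^{-1})$. The third weight we need is
\[
m_*=\frac1{1+|t||k|_1}\le1.
\]

\subsection{Connected kernels of one electron}

On a single copy of $\F$ put $\nu_P=\frac12(P-\Pf)^2-\frac12P^2+\Hf$. This operator multiplies a kernel by
\[
|k|_1-P\cdot\underline k+\tfrac12\underline k^2\ \ge\ (1-\Pm)|k|_1,\qquad\underline k=k_1+\dots+k_n,
\]
and $|D\nu_P|\le C|k|_1$.

\begin{lemma}\label{conn}
There are creation polynomials $Y_n(P)\in\cS(1)$ and functions $e_n(P)$, bounded uniformly in $\si$, with the following property. The formal series $Y=\sum_{n\ge1}\la^nY_n$ and $e=\frac12P^2+\sum_{n\ge1}\la^ne_n$ satisfy
\begin{equation}\label{conj}
e^{-Y}\big(H_\si(P,\la)-e\big)e^Y=\nu_P+Y'\cdot\Pf+\la\,a(v^\si),\qquad Y':=[\Pf,Y].
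\end{equation}
The sum $e^{[M]}$ of the terms of $e$ of order at most $M$ obeys
\begin{equation}\label{eM}
|E-e^{[M]}|\le CT^{-L-2}\qquad\text{for }|\la|\le T^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
Creation polynomials commute with each other. Therefore conjugation by $e^Y$ replaces $\Pf$, $\Hf$, $a(v^\si)$ by $\Pf+Y'$, $\Hf+[\Hf,Y]$, $a(v^\si)+[a(v^\si),Y]$. It follows that (\ref{conj}) is equivalent to the equation
\begin{equation}\label{cc}
\nu_PY+\tfrac12Y'\cdot Y'+\la[a(v^\si),Y]+\la a^*(v^\si)=e-\tfrac12P^2
\end{equation}
between creation polynomials, where $\nu_P$ acts on the kernels of $Y$. We take $Y$ without constant term. At order $\la^n$, the constant part of (\ref{cc}) determines $e_n$ and the rest determines $Y_n$, in terms of lower orders.

We claim that a kernel of $Y_n$ with $r$ photons satisfies
\begin{equation}\label{tree}
|DY_n|\le\frac C{|k|_1}\prod_{l=1}^r|k_l|^{-1/2},
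\end{equation}
and vanishes unless $\si\le|k_l|\le1$. Assume this at lower orders. The kernels of $Y'$ carry the extra factor $\underline k$, so they are bounded by $C\prod|k_l|^{-1/2}$. The same bound follows for $Y'\cdot Y'$, and it is obvious for $a^*(v^\si)$. It also holds for $[a(v^\si),Y]$, because
\[
\int_{|k|\le1}\frac{dk}{|k|\,(|k|_1+|k|)}\le C.
\]
Derivatives obey the same bounds. Division by $\nu_P$ gives (\ref{tree}) at order $n$, and the constant part gives $|e_n|\le C$. Since $\prod|k_l|\le|k|_1$, (\ref{tree}) implies $Y_n\in\cS(1)$.

By (\ref{conj}), $e^Y\Omega$ is a formal eigenvector of $H_\si(P,\la)$ with eigenvalue $e$. Pairing it with the Taylor series of $\psi_\si$ gives $(e-E_\si)\langle\psi_\si,e^Y\Omega\rangle=0$ as formal series. The scalar product has constant term $1$, so $e$ is the Taylor series of $E_\si$. Now use Proposition~\ref{spec}(c) with $\eta$ from (\ref{par}); it applies for $|\la|\le T^{-a}$ when $T$ is large. We get
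\[
|E-e^{[M]}|\le C\si+C(|\la|\si^{-\eta})^{M+1}\le CT^{-L-2}.\qedhere
\]
\end{proof}

\subsection{Transport equation and photon exchange}

Let $\nu=\sum_{j\ge1}\nu_{p_j}^{(j)}$. It multiplies kernels by a function comparable to $|k|_1$.

\begin{lemma}\label{transport}
Let $R\in\cS(|t|^{-1})$ vanish near $t=-s_0T$, and extend it by zero to earlier times. Then the solution of $i\pa_tG=\nu G+R$ with $G(-s_0T)=0$ belongs to $\cS(m_*)$.
\end{lemma}

\begin{proof}
We have $G(t)=-i\int_0^\infty e^{-is\nu}R(t-s)\,ds$. Split $R$ smoothly into $O(\log T)$ pieces $R_\tau$ supported in $\tau/2\le|t|\le2\tau$, with $\tau$ dyadic. Only pieces with $\tau\ge|t|/2$ contribute to $G(t)$, and for them $s\le2\tau$. We omit the common factor $\prod|k_l|^{-3/2}$ from the bounds.

Suppose $\tau|k|_1\le1$. The integral is $\lesssim1$. A derivation costs at most $Cs|k|_1\le C$ when it hits the exponential. The derivation $t\pa_t$ costs $C|t|/\tau\le C$ when it hits $R_\tau$.

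Suppose $\tau|k|_1>1$, and integrate by parts $n$ times in $s$. The boundary terms are multiples of $\nu^{-l-1}\pa_t^lR_\tau(t)$ with $l<n$. They are $\lesssim(\tau|k|_1)^{-1}$, with all their derivatives. The remainder is $\lesssim(\tau|k|_1)^{-n}$, and each derivation costs at most $C\tau|k|_1$. We take $n$ larger than the order of $D$.

In both cases the contribution to $DG$ is $\lesssim(1+\tau|k|_1)^{-1}\le2m_*$.
\end{proof}

Next we write the exchange terms of (\ref{id}) in momentum space. Let $p^{ij}(k)$ be obtained from $p$ by replacing $p_j$ with $p_j-k$ and, if $i\ge1$, $p_i$ with $p_i+k$. For $F(t,p)$ supported in $\mathcal K$, a change of variables gives $[I_{t,x}a_i(w_{ij})F]=[I_{t,x}B_{ij}F]$, where
\begin{align*}
(B_{ij}F)(p)&=\int v^\si(k)\,e^{i\varphi_{ij}}\,a_i(k)F(p^{ij}(k))\,dk,\\
\varphi_{ij}&=\cE(t,p)-\cE(t,p^{ij}(k))-\delta_{i0}|k|t.
\end{align*}
For $p\notin\cB^N$ we put $\cE(t,p)=0$; this value cancels in $[I_{t,x}B_{ij}F]$. Fix $r>0$ so small that the $4(M+2)r$-neighbourhood of $\supp h$ lies in $\mathcal K$. Inserting $1=(1-\chi_r)+\chi_r$ into the $k$-integral, we split
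\[
\sum_{j\ge1}\sum_{i\ne j}B_{ij}=B+B^{\rm far}.
\]
The operator $B$ enlarges the support in $p$ by less than $4r$.

\begin{lemma}\label{exch}
Let $F\in\cS(1)$ be supported within distance $4Mr$ of $\supp h$. Then $BF\in\cS(|t|^{-1})$, and $\|B^{\rm far}F\|_{L^2(dp;\mathfrak F)}\lesssim|t|^{-n}$ for every $n$.
\end{lemma}

\begin{proof}
The gradient $\nabla_k\varphi_{ij}$ equals $y_j-y_i$ for $i\ge1$ and $y_j-tk/|k|$ for $i=0$. The trajectories are evaluated at $p^{ij}(k)\in\mathcal K$. By (\ref{sep}), the gradient has length at least $c|t|$. As a function of $k$, the amplitude is $\lesssim|k|^{-2}$, and each $k$-derivative costs $|k|^{-1}$. On the support of $1-\chi_r$ we have $|D\varphi_{ij}|\le C|t||k|$, so derivations only produce powers of $1+|t||k|$. Both statements now follow from Lemma~\ref{osc} with $\tau=|t|$.
\end{proof}

\subsection{The expansion}

\begin{proof}[Proof of Proposition~\ref{propB}]
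In the power series below we expand only in the explicit factors of $\la$. The dependence on $\la$ through $\cE$, $\theta$ and $\rho(0)/\la$ stays in the coefficients. This is allowed for in the classes $\cS(m)$, since $D$ includes $\pa_\la$.

\emph{Initial data.} At $t=-s_0T$ we have $U^\as(t)\Psi=[\,he^{i\theta}e^{-it\Hf}W(-\rho(0))\Xi\,]$. Put $f=-\chi_\si\rho(0)/\la$ and
\[
F_n^{\rm in}=\frac1{n!}\,h\,e^{i\theta(-s_0T)}\big(a_0^*(f)-a_0(f)\big)^n\,\Xi,
\]
with $\Xi$ in copy $0$ and the vacuum in the other copies. By Lemma~\ref{field}, $F_n^{\rm in}\in\cS(1)$. As $|k|_1=0$ on its kernels, it also belongs to $\cS(m_*)$ and is annihilated by $\nu$. Lemma~\ref{field} also gives $\|(1-\chi_\si)\rho(0)\|\le CT\si$. Taylor's formula for the unitary group $s\mapsto W(sf)$ then yields, at $t=-s_0T$,
\begin{equation}\label{init}
\Big\|U^\as(t)\Psi-\sum_{n\le M}\la^n[I_{t,x}F_n^{\rm in}]\Big\|\lesssim T\si+|\la|^{M+1}.
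\end{equation}

\emph{Formal solution.} We solve, up to order $\la^M$, the equation
\begin{equation}\label{feq}
i\pa_tF=\Big(\sum_{j\ge1}\big(H_\si^{(j)}-e\big)(p_j,\la_t)+\la_tB\Big)F,\qquad F(-s_0T)=\sum_n\la^nF_n^{\rm in}.
\end{equation}
Write $F=e^{\mathbf Y}G$ with $\mathbf Y=\sum_{j\ge1}Y^{(j)}(p_j,\la_t)$. By (\ref{conj}), the equation becomes
\begin{equation}\label{geq}
i\pa_tG=\nu G+\Big(\sum_{j\ge1}Y'^{(j)}\cdot\Pf^{(j)}+\la_t\sum_{j\ge1}a_j(v^\si)-i\dot{\mathbf Y}+\la_te^{-\mathbf Y}Be^{\mathbf Y}\Big)G,
\end{equation}
with the same initial data. Each of the four terms in the bracket is of order at least one in $\la$ and vanishes near $t=-s_0T$. The coefficients of each term map $\cS(m_*)$ into $\cS(|t|^{-1})$:
\begin{itemize}
\item $\Pf^{(j)}$ multiplies a kernel by a factor of size at most $|k|_1$, and $|k|_1m_*\le|t|^{-1}$. The coefficients of $Y'$ lie in $\cS(1)$.
\item For $a_j(v^\si)$ we use $\int_{|k|\le1}|k|^{-2}(1+|t||k|)^{-1}dk\lesssim|t|^{-1}$.
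\item The coefficients of $\dot{\mathbf Y}$ carry a factor $1/T\le s_0/|t|$.
\item The last term is covered by Lemma~\ref{exch}.
\end{itemize}
Lemma~\ref{transport} and induction on $n$ therefore give coefficients $G_n\in\cS(m_*)$, $n\le M$, which solve (\ref{geq}). They are supported within distance $4nr$ of $\supp h$. Hence the coefficients $F_n$ of $F$ lie in $\cS(1)$. We set
\[
F^{[M]}=\sum_{n\le M}\la^nF_n,\qquad Z(t,\la)=[I_{t,x}F^{[M]}].
\]

\emph{Error of the formal solution.} The map $F\mapsto[I_{t,x}F]$ is $I$ composed with a unitary map from $L^2(dp;\mathfrak F)$ to $L^2(dx;\mathfrak F)$. It is thus bounded on vectors of bounded photon number. By (\ref{id}), $(H(\la_t)-i\pa_t)Z$ is the sum of four terms. For $|\la|\le T^{-a}$ they are bounded as follows.
\begin{itemize}
\item The terms of order greater than $M$ left over from (\ref{feq}), with $e$ replaced by $e^{[M]}$, are $\lesssim|\la|^{M+1}$.
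\item The term with $e^{[M]}-E$ is $\lesssim T^{-L-2}$, by (\ref{eM}).
\item The term $(H-H_\si)Z$ is $\lesssim\|v-v^\si\|\le C\si$.
\item The term with $B^{\rm far}$ is $\lesssim|t|^{-n}$ for every $n$.
\end{itemize}
We integrate over $[-s_0T,-t_0]$ and use (\ref{init}) and (\ref{par}). The result is
\begin{equation}\label{almost}
\|\cW_T^-(\la)\Psi-e^{-it_0H(\la)}Z(-t_0,\la)\|\lesssim T^{-L-1}.
\end{equation}

\emph{The interval $[-t_0,0]$.} The vector $Z(-t_0,\la)$ has bounded photon number. Its $\la$-derivatives of order $l$ are $\lesssim t_0^l$, because $F_n\in\cS(1)$ and the derivatives of $\cE(-t_0,p)$ are $O(t_0)$. We replace $Z(-t_0,\la)$ by its Taylor polynomial of degree $M$, and $e^{-it_0H(\la)}$ by its Dyson series up to order $M$. By (\ref{dyson}), the error is $\lesssim(|\la|t_0)^{M+1}\le T^{-L-2}$. The product is a polynomial $Q_T$ of degree at most $2M$, and (\ref{almost}) completes the proof.
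\end{proof}

\section{The Rutherford formula}\label{ruth}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We first show that
\begin{equation}\label{low}
\cW_1^-\Psi=\cW_1^+\Psi,\qquad \xi:=\cW_2^-\Psi-\cW_2^+\Psi=\mathcal Th\otimes\Omega\quad\text{outside }\supp h.
\end{equation}
By Theorem~\ref{thm1}(b) the coefficients converge in norm, so it is enough to compute their pointwise limits in momentum space. We factor $\cW_T^\pm=(U(0,t)e^{-itH_0})(e^{itH_0}U^\as(t))$. With $V_T(t)=g(t/T)e^{itH_0}Ve^{-itH_0}$, the first factor is
\[
1-i\la\int_{\pm\infty}^0dt\,V_T(t)-\la^2\int_{\pm\infty}^0dt\int_{\pm\infty}^tds\,V_T(t)V_T(s)+\dots.
\]
The second factor commutes with $p$. Since $E$ is even in $\la$, it equals
\[
1+\la\big(a^*(f_T^\pm)-a(f_T^\pm)\big)+O(\la^2),\qquad f_T^\pm=iv\sum_j\int_{\pm\infty}^0g(s/T)e^{is(|k|-k\cdot p_j)}ds.
\]
Locally uniformly in $\omega\ne0$, and uniformly in $t$,
\begin{equation}\label{ibp}
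\int_{\pm\infty}^tg(s/T)e^{is\omega}ds=e^{it\omega}\Big(\frac{g(t/T)}{i\omega}+\frac{g'(t/T)}{T\omega^2}+O(T^{-2})\Big).
\end{equation}
Hence a term in which every time integration has a non-zero frequency has the same limit for both signs.

This applies to all terms that only create photons, since their frequencies are at least half the sum of the photon energies. It covers the whole first order and the two-photon part of the second order. Outside $\supp h$, the vacuum part of the second order consists of two kinds of terms.

In the first kind, the modifier creates a photon and $V_T$ absorbs it. For fixed $p'\notin\supp h$, its momentum $k$ stays away from zero. The frequency $p_j\cdot k+\frac12k^2-|k|$ is negative, since $|p_j|<1/2$ and $|k|\le1$. So these terms cancel in $\xi$ as well.

In the second kind, one electron emits a photon and the other absorbs it. With $p$ and $q$ as in (\ref{T}), emission by electron $1$ or $2$ has the frequency
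\[
\omega_1=|q|+\tfrac12(p_1'^2-p_1^2)>0,\qquad\omega_2=|q|+\tfrac12(p_2'^2-p_2^2)>0,
\]
and $q$ stays away from zero. Apply (\ref{ibp}) to the $s$-integral. The remaining phase is $t\Delta$, where $\Delta=\frac12(|p'|^2-|p|^2)$. Since $\nabla_q\Delta=p_1-p_2\ne0$ on $\supp h$, the $q$-integral decays rapidly in $t$. So the two corrections in (\ref{ibp}) contribute $O(1/T)$, and the limit is
\[
i\int_{\pm\infty}^0dt\int dq\,e^{it\Delta}\,v(q)^2\Big(\frac1{\omega_1}+\frac1{\omega_2}\Big)h(p).
\]
In the difference of the two signs, the $t$-integral gives $2\pi\delta(\Delta)$. For $\Delta=0$ we have $\omega_{1,2}=|q|\pm q_0$, hence $v^2(\omega_1^{-1}+\omega_2^{-1})=\chi^2/(|q|^2-q_0^2)$. This proves (\ref{low}).

By (\ref{low}) and the conservation of $|p|$ in (\ref{T}), the vector $\xi$ lies in $\cH^\as$. By (\ref{expW}) and density, $\cW^+(\la)\xi\to\xi$ as $\la\to0$. Hence (\ref{expW}) and (\ref{low}) give
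\[
\cW^-\Psi=\cW^+\Psi+\la^2\xi+O(|\la|^3)=\cW^+(\Psi+\la^2\xi)+o(\la^2).
\]
Applying $(\cW^+)^*$, we obtain $S\Psi=\Psi+\la^2\xi+o(\la^2)$ in norm. Both assertions of the theorem follow.
\end{proof}

\section{Non-stationary phase arguments}\label{nsp}

\begin{lemma}\label{osc}
Let $\tau>0$ and $n\geq0$. Let $b$ be smooth on $\R^3\setminus\{0\}$, possibly vector-valued, and supported in $|k|\le C$. Let $\varphi$ be real and smooth near the support of $b$ in $\R^3\setminus\{0\}$. Suppose that on this support
\[
|\pa^\gamma b|\le C_\gamma|k|^{-2-|\gamma|}(1+\tau|k|)^n,\qquad|\nabla\varphi|\ge c\tau,\qquad
|\pa^\gamma\nabla\varphi|\le C_\gamma\tau|k|^{-|\gamma|}.
\]
Then $|\int be^{i\varphi}dk|\le C/(1+\tau)$. If $b=0$ for $|k|\le\si$, the integral is bounded by $C_L\tau^{-1}(\si\tau)^{-L}$ for every $L$.
\end{lemma}

\begin{proof}
Use a dyadic partition of unity in $|k|$. The piece at $|k|\sim r$ is bounded by $Cr(1+\tau r)^n$, and each integration by parts gains a factor $(\tau r)^{-1}$. So it is bounded by $C_Lr(1+\tau r)^{-L}$ for every $L$. Now sum over $r$.
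\end{proof}

\begin{lemma}\label{field}
Put $\rho_j^{(0)}=-\la_tv/\nu_j$ and $\rho_j^{(l+1)}=i\nu_j^{-1}\pa_t\rho_j^{(l)}$. Let $D$ contain no time derivatives. Then, for $n\geq 1$,
\begin{align}
|D\rho_j|+|D(\rho_j/\la)|&\le C|k|^{-3/2}\min(1,T|k|),\label{f1}\\
\Big|D\Big(\rho_j-\sum_{l<n}\rho_j^{(l)}\Big)\Big|&\le C|k|^{-3/2}(T|k|)^{-n}\qquad\text{for }T|k|\ge1,\label{f2}\\
|D\dot\theta|&\le\frac{C\log T}{1+|t|},\qquad|D\theta|\le C(\log T)^2.\label{f3}
\end{align}
The function $\rho_j^{(1)}$ is purely imaginary, and $\rho_j^{(l)}=0$ for $l\ge1$ and $-T\le t\le0$.
\end{lemma}

\begin{proof}
By (\ref{conv}), $\nu_j\ge(1-\bar u)|k|$, and $|D(T\pa_t)^l\nu_j|\le C|k|$. Hence $|D\rho_j^{(l)}|\le C|k|^{-3/2}(T|k|)^{-l}$. A derivation applied to the exponential in (\ref{rhoj}) costs at most $C(1+T|k|)$. This proves (\ref{f1}) for $T|k|\le1$.

The difference $r_n=\rho_j-\sum_{l<n}\rho_j^{(l)}$ solves $i\dot r_n=\nu_jr_n-\nu_j\rho_j^{(n)}$ and vanishes at $t=-s_0T$. So for $T|k|\ge1$ and $D$ of order $d$,
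\[
|Dr_n|\le C|k|^{-3/2}(T|k|)^{1+d-n}.
\]
Using this with $n+d+1$ in place of $n$, we obtain (\ref{f2}) and the rest of (\ref{f1}). The argument for $\rho_j/\la$ is the same. The last sentence of the lemma follows from the definitions, since all derivatives of $g$ vanish on $[-1,0]$.

Now insert (\ref{rho}) into $\dot\theta$. The terms involving only electron $j$ combine to $-\re\int\la_tv(\rho_j-\rho_j^{(0)})\,dk$. This is $O(T^{-1}\log T)$, together with its derivatives. The other terms are oscillatory integrals with phases $k\cdot(y_i-y_j)$, $i\ne j$, or $k\cdot y_j-|k|t$. By (\ref{sep}), (\ref{f1}) and Lemma~\ref{osc}, they and their derivatives are $O((1+|t|)^{-1})$. This proves (\ref{f3}).
\end{proof}

We call an amplitude $A(x,p)\in\F$ \emph{admissible} if it is smooth in $p$, vanishes for $p\notin\supp h$, and satisfies $\|\pa_p^\gamma A\|\le C_\gamma T^{C+|\gamma|/2}$ uniformly in $x$.

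\begin{lemma}\label{packet}
Let $A$ be admissible, $-s_0T\le t\le-T$ and $0<\eps<1/4$. Write $y=(y_1(t),\dots,y_N(t))$. Then, for every $L$,
\[
\|[A]\|_\cH\le CT^{3N\eps}\sup\big\{\|A(x,p)\|:|x-y|\le2T^{1/2+\eps}\big\}+C_LT^{-L}.
\]
\end{lemma}

\begin{proof}
The $p$-gradient of the phase is $x-y$, and all $p$-derivatives of $y$ are $O(T)$. Split $A$ with a smooth cut-off in $|x-y|/T^{1/2+\eps}$. Both parts are admissible.

On the outer part $|x-y|\ge T^{1/2+\eps}$. There each integration by parts in $p$ gains a factor $CT^{1/2}/|x-y|$. So this part is negligible in $L^2(dx;\F)$.

The inner part is supported in $|x|\le CT$. By (\ref{conv}), the map $p\mapsto y/t$ satisfies $|y(p)-y(p')|\ge\frac12T|p-p'|$. For fixed $x$, the $p$-integral therefore extends over a set of volume at most $CT^{3N(-1/2+\eps)}$. Multiplying by the square root $CT^{3N/2}$ of the volume in $x$ gives the claim.
\end{proof}

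\appendix
\section{Ground states with an infrared cut-off}\label{app}

Here we prove Proposition~\ref{spec}. Put $w=v^\si$, $\delta=(1-\Pm)/6$ and $R_0=\Pm+\delta=1-5\delta$. Let $\eta'=\min(\eta,1)/4$ and $\si_n=\varrho^n$, where $0<\varrho<2/5$ is chosen below. Let $\F_n$ be the Fock space over $\{|k|\ge\si_n\}$. Let $H_n(\zeta)$ be the fiber Hamiltonian on $\F_n$ with form factor $w\mathbf 1_{|k|\ge\si_n}$. It is an analytic family of type A in $\zeta=(P,\la)\in\mathbb C^4$. In Steps 1 and 2 the constants $C$ depend neither on $n$ nor on $\varrho$.

\medskip\noindent\emph{Step 1. Real parameters.} Let $E_n=\inf\operatorname{spec}H_n$. The bound $\pm\Phi(w)\le\Hf+C$ and the vacuum trial state give
\[
E_n(P')\ge P\cdot P'-\tfrac12P^2-C|\la|,\qquad E_n(P)\le\tfrac12P^2,
\]
for all $P'$ and $|P|\le1-|\la|$. The function $E_n(P)-P^2/2$ is concave, being an infimum of affine functions. It takes values in $[-C|\la|,0]$ for $|P|\le1-\delta$. So it has Lipschitz constant $C|\la|$ for $|P|\le1-2\delta$. We use this for $|q|\le\delta$, and the displayed bounds for $|q|\ge\delta$. For small $\la$ we find
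\begin{equation}\label{lip}
E_n(P-q)\ge E_n(P)-(1-4\delta)|q|,\qquad|P|\le R_0,\quad q\in\R^3.
\end{equation}
In particular, free photons cannot lower the energy, and $E_n=E_\si$ once $\si_n\le\si$. We also have, uniformly in real $P'$ and $|\la|\le1$,
\begin{equation}\label{rel}
\|(P'-\Pf)Z\|+\|\Phi(w\mathbf 1_{|k|\ge\si_n})Z\|\le C\big(\|H_n(P',\la)Z\|+\|Z\|\big).
\end{equation}

\medskip\noindent\emph{Step 2. Complex parameters.} Let $r_n=r_0c_1^n$ and $R_{n+1}=R_n-C_1r_n$. Let $\mathcal R_n$ be the real set $\{|P|\le R_n,\ |\la|\le\la_*\}$. The constants are chosen in the following order. First $C_1$ is large and $c_1$ is small, independently of $\varrho$. Then $\varrho$ is so small that $c_1\ge\varrho^{\eta'}$. Finally $r_0$ and $\la_*$ are small; in particular $R_n\ge\Pm+\delta/2$ for all $n$.

We prove the following statement by induction.

\begin{quote}
$(\mathrm A_n)$ In the complex $r_n$-neighbourhood of $\mathcal R_n$, the operator $H_n$ has an algebraically simple eigenvalue $E_n$. It is holomorphic, with $|\nabla_PE_n|\le1-3\delta$ and $|\pa_\la E_n|\le C_0$, and
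\[
\|(H_n-E_n-z)^{-1}\|\le2/|z|\qquad\text{for }z\ne0,\ \re z\le\delta\si_n.
\]
\end{quote}

Here $C_0-1$ is the bound on $|\pa_\la E_n|$ at real points which follows from (\ref{rel}). For real $\zeta$ the eigenvalue is necessarily the bottom of the spectrum. The operator $H_0(\zeta)$ is free and its photons have $|k|\ge1$, so $(\mathrm A_0)$ holds for small $r_0$.

Assume $(\mathrm A_n)$, and let $\zeta$ be within distance $r_n$ of a point $\zeta_0\in\mathcal R_{n+1}$. We claim that for real $q$ and $\omega>0$ with $|q|\le\omega$,
\begin{equation}\label{res}
\big\|\big(H_n(P-q,\la)+\omega-E_n(\zeta)-z\big)^{-1}\big\|\le\frac C{\omega+|z|}\qquad\text{if }\re z\le\tfrac52\delta\omega.
\end{equation}
Suppose first that $\omega\le C_1r_n$. We apply $(\mathrm A_n)$ at $(P-q,\la)$, with the spectral parameter $z'=z-\omega+E_n(P)-E_n(P-q)$. It satisfies $\re z'\le-\delta\omega/2$ and $|z'-z|\le2\omega$. Hence $|z'|\ge c(\omega+|z|)$, and (\ref{res}) follows. Suppose next that $\omega>C_1r_n$. At $\zeta_0$ the bound follows from (\ref{lip}) and the spectral theorem. By (\ref{rel}), passing from $\zeta_0$ to $\zeta$ is a perturbation of relative size $Cr_n(1+1/\omega)\le Cr_0+C/C_1\le1/2$. This proves (\ref{res}).

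Write $\F_{n+1}=\F_n\otimes\F^{\rm sh}$, where the second factor belongs to the shell $\si_{n+1}\le|k|<\si_n$. Let $w^{\rm sh}$ be the part of $w$ in this shell, and put $\tilde H=H_{n+1}-\la\Phi(w^{\rm sh})$. On the vacuum of $\F^{\rm sh}$, the operator $\tilde H$ equals $H_n(\zeta)$. On the complement it is a direct integral of operators $H_n(P-q,\la)+\omega$ with $\omega\ge\si_{n+1}$ and $|q|\le\omega$. So $(\mathrm A_n)$ and (\ref{res}) give
\[
\|(\Hf^{\rm sh}+|z|)(\tilde H-E_n-z)^{-1}\|\le C\qquad\text{for }z\ne0,\ \re z\le\tfrac52\delta\si_{n+1}.
\]
We also have $\|\Phi(w^{\rm sh})(\Hf^{\rm sh}+\si_n)^{-1}\|\le C$. Hence, for such $z$ with $|z|\ge\delta\si_{n+1}/4$, the perturbation $\la\Phi(w^{\rm sh})$ has relative size $C|\la|/\varrho\le1/2$. By the Neumann series, the resolvent of $H_{n+1}-E_n$ is bounded there by $C/|z|$. By continuity of the Riesz projection, the remaining disc contains exactly one eigenvalue $E_{n+1}-E_n$, which is simple.

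The function $z(H_{n+1}-E_{n+1}-z)^{-1}$ has a removable singularity at $z=0$. By the maximum principle it is bounded by $C$ for $\re z\le2\delta\si_{n+1}$. In particular the eigenprojection $\Pi_{n+1}$ is bounded by $C$. By (\ref{rel}), so is $\nabla_\zeta E_{n+1}=\operatorname{tr}(\nabla_\zeta H_{n+1}\,\Pi_{n+1})$.

At $\zeta_0$ the operator is self-adjoint, with a gap of at least $2\delta\si_{n+1}$. So there the same function has norm at most $1$ for $\re z\le\delta\si_{n+1}$. Also $|\nabla_PE_{n+1}|\le1-4\delta$ at $\zeta_0$, by (\ref{lip}). By Cauchy's estimate, these quantities and $\pa_\la E_{n+1}$ change by at most $Cc_1\le\delta$ within distance $c_1r_n$ of $\zeta_0$. This proves $(\mathrm A_{n+1})$.

\medskip\noindent\emph{Step 3. The vectors.} From now on constants may depend on $\varrho$. Fix $n$ with $\si_n\le\si<\si_{n-1}$, so that $r_n\ge c\si^{\eta'}$. Cauchy's estimates give the bounds on $\pa^\gamma_\zeta E_\si$ in (c).

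For real $\zeta$ the operator $H_n$ commutes with complex conjugation. On the convex set $\mathcal R_{n+1}$ we choose the real normalized ground state $\psi$ continuously, with $\psi(P,0)=\Omega$. Near $\zeta_0$ it equals $\Pi_n\psi(\zeta_0)/\langle\psi(\zeta_0),\Pi_n\psi(\zeta_0)\rangle^{1/2}$. So it extends holomorphically to a ball of radius $cr_n$, with $\|\psi\|\le C$.

Since $\psi$ is real and normalized, $\Pi_n\pa_\la\psi=0$. Let $X$ be the reduced resolvent of $K=H_n-E_n$ applied to $\pa_\la\psi$. On a smaller ball $X$ is holomorphic, $KX=\pa_\la\psi$, and $\|X\|\le C/(\si r_n)$. With $\psi_\si=\psi$ and $X_\si=X$, this proves (a).

Let $KZ=Z'$. The pull-through formula \cite{Fr73} reads
\begin{equation}\label{pull}
a(k_1)\cdots a(k_l)Z=\mathcal G\Big(a(k_1)\cdots a(k_l)Z'-\la\sum_iw(k_i)\prod_{j\ne i}a(k_j)Z\Big),
\end{equation}
where $\mathcal G=(H_n(P-\underline k,\la)+|k|_1-E_n(\zeta))^{-1}$. By (\ref{res}), $\|\mathcal G\|\le C/|k|_1$.

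Let $b(k)=\la_1|k|^{-3/2}$ for $\si\le|k|\le1$, and $b(k)=0$ otherwise. Denote by $\|Z\|_b$ the least constant such that $\|a(k_1)\cdots a(k_l)Z\|\le\|Z\|_b\prod_ib(k_i)$ for all $l\ge0$ and almost all $k_i$. We have $w(k)\le|k|b(k)/\la_1$. If $\la_*+r_0$ is small compared with $\la_1$, induction on $l$ in (\ref{pull}) gives
\[
\|Z\|_b\le\|Z\|+C\si^{-1}\|Z'\|_b.
\]
Hence $\|\psi\|_b\le C$. Cauchy's estimate gives $\|\pa_\la\psi\|_b\le C/r_n$, and then $\|\si X\|_b\le C/r_n$. Each further derivative in $\zeta$ costs $C/r_n$. Moreover,
\[
\|e^{2\mu\cN}Z\|^2=\sum_l\frac{(e^{4\mu}-1)^l}{l!}\int\|a(k_1)\cdots a(k_l)Z\|^2dk\le\|Z\|_b^2\,\si^{-4\pi e^{4\mu}\la_1^2}.
\]
Choose $\la_1$ with $4\pi e^{4\mu}\la_1^2\le\eta'$. This proves the statement on photon momenta and the first bound in (b), even with $2\mu$ in place of $\mu$.

For real $\zeta$ and $l=1$, formula (\ref{pull}) gives
\[
a(k)\psi=-\la w\,\mathcal G\psi,\qquad a(k)X=\mathcal G\big(\pa_\la(a(k)\psi)-\la wX\big).
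\]
By (\ref{rel}) and the resolvent identity, each derivative of $\mathcal G$ in $k$ or $\la$ costs at most $C/\si$ on the support of $w$. Each $k$-derivative of $w$ costs the same. Integration by parts in $k$ therefore gives the second bound in (b) without the weight $e^{\mu\cN}$. The weight is restored by the inequality $\|e^{\mu\cN}Z\|^2\le\|Z\|\,\|e^{2\mu\cN}Z\|$.

\medskip\noindent\emph{Step 4. The energy.} By Step 2, $E_\si$ is a simple isolated eigenvalue on $\F_{n+1}$, so we may differentiate it in $\si$. The Hellmann--Feynman formula and the expression for $a(k)\psi$ give
\begin{equation}\label{HF}
\pa_\si E_\si=-\la^2\int\pa_\si\big(v^\si(k)^2\big)\,\langle\psi,\mathcal G(k)\psi\rangle\,dk.
\end{equation}
The integral extends over $\si\le|k|\le2\si$, and $\int|\pa_\si(v^\si)^2|\,dk\le C\si$. Hence $|\pa_\si E_\si|\le C$. We have $E_\si\to E$ as $\si\to0$, because $\pm\Phi(v-v^\si)\le C\si^{1/2}(\Hf+1)$. So $|E-E_\si|\le C\si$ for $|P|\le\Pm+\delta/4$.

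The second derivatives of $E-E_\si$ are $O(\si^{-2\eta'})$, by Step 3 and Theorem~\ref{AH}. Taking difference quotients with step $\si^{1/2+\eta'}$, we get $|\nabla E-\nabla E_\si|\le C\si^{1/2-\eta'}$ for $|P|\le\Pm$.

Finally, $\psi(P-k)$ is an eigenvector of $\mathcal G(k)$, and $\|\psi(P)-\psi(P-k)\|\le C|k|\si^{-\eta'}$. Therefore, for $\si\le|k|\le2\si$,
\[
\langle\psi,\mathcal G(k)\psi\rangle=\frac1{E_\si(P-k)+|k|-E_\si(P)}+O(\si^{-\eta'})
=\frac1{|k|-k\cdot\nabla E}+O(\si^{-1/2-\eta'}).
\]
Inserting this into (\ref{HF}) and integrating from $0$ to $\si$ gives the last formula in (c). \qed

\end{document}
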